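\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{ppn}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}

\title{Polynomial spacetime bounds for energy--subcritical\\ wave equations in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing and defocusing wave equation on $\R^{1+d}$, $d\ge4$, with a power strictly between the conformal and the energy--critical one. We prove that the scattering norm of any solution is at most a fixed power of the supremum in time of its critical Sobolev norm. No symmetry is assumed, and no bound of slower than power growth is possible. The main tool is an interaction estimate for the stress--energy tensor, obtained by induction over Lorentz boosted boxes, which holds for both signs of the nonlinearity. We also show that the critical norm of a finite energy solution which blows up at time $T_+$ is at least $c|\log(T_+-t)|^{1/2}$ at all times near $T_+$.
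\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real--valued solutions of
\begin{equation}\label{nlw}
\p_t^2u-\Delta u+\mu|u|^{p-1}u=0,\qquad \vec u(0)=(u_0,u_1)\in\HH^s:=\dot H^s\times\dot H^{s-1}(\R^d),
\end{equation}
where $\vec u=(u,\p_tu)$ and $s=\frac d2-\frac2{p-1}$. The equation is \emph{defocusing} if $\mu=1$ and \emph{focusing} if $\mu=-1$. Its scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$ preserves the norm of $\HH^s$. The conserved energy
\[
E(\vec u)=\int\frac12|\nabla u|^2+\frac12|\p_tu|^2+\frac\mu{p+1}|u|^{p+1}\,dx
\]
is at the level of $\HH^1$, and \eqref{nlw} is \emph{energy--subcritical} if $s<1$. We assume throughout that
\begin{equation}\label{range}
d\ge4,\qquad \tfrac12<s<1,\qquad\text{that is,}\quad 1+\tfrac4{d-1}<p<1+\tfrac4{d-2}.
\end{equation}
The problem is then locally well--posed \cite{LS}, and the long time behavior is governed by the norm of
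\[
S(I)=L^{\frac{(p-1)(d+1)}2}_{t,x}(I\times\R^d).
\]
If this norm is finite on the maximal forward interval $[0,T_+)$, then $T_+=\infty$ and $u$ scatters in $\HH^s$.

Solutions which stay bounded in $\HH^s$ are said to be of \emph{type II}. For $s=1$ the ground state of the focusing equation is a type II solution that does not scatter. For $s>1$, scattering of type II solutions was proved in several settings in \cite{KM,KV,DKM}.

For $s<1$, Shen \cite{Shen} and Dodson and Lawrie \cite{DL} proved that radial type II solutions scatter when $d=3$; see also \cite{DY}. Our starting point is the theorem of Rodriguez \cite{Rod}: radial type II solutions are global and scatter when $d=4,5$ and $\frac12\le s<1$, for both signs. Without symmetry, Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} treated the defocusing equation for $d=3$ and $\frac12<s<1$. Killip, Stovall and Visan \cite{KSV} showed that blow--up from $H^1\times L^2$ data forces the critical norm to diverge along a sequence of times. For radial solutions of the defocusing equation, Dodson \cite{Drad} has removed the type II hypothesis.

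The results just quoted on the focusing equation and on nonradial solutions are proved by compactness, and they do not say how large $\|u\|_{S(I)}$ can be in terms of the critical norm. Explicit bounds, of exponential type, were obtained for the defocusing energy--critical equation in \cite{Tao,Dcrit}. Our main result is a polynomial bound in the whole range \eqref{range}.

\begin{thm}\label{thm1}
Assume \eqref{range} and let $\mu\in\{\pm1\}$. There is $C=C(d,p)$ such that every solution $u$ of \eqref{nlw} on an interval $I$ satisfies
\begin{equation}\label{main}
\|u\|_{S(I)}\le C\Big(1+\sup_{t\in I}\|\vec u(t)\|_{\HH^s}\Big)^C.
\end{equation}
In particular, a solution which is bounded in $\HH^s$ on $[0,T_+)$ has $T_+=\infty$ and scatters as $t\to+\infty$.
\end{thm}

The form of \eqref{main} is optimal. Indeed, take the sum of $k$ widely separated translates of a small datum in $C_0^\infty\times C_0^\infty$. On $[0,1]$ the solution has critical norm $\simeq k^{1/2}$ and $S$ norm $\simeq k^{2/((p-1)(d+1))}$. We do not determine the best exponent. The endpoint $s=\frac12$ of \cite{Rod} is not covered, since the strict inequality $4-4s<3-2s$ is essential in Section 4.

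One may also ask whether the critical norm of a nonscattering solution tends to infinity along all times. We prove this only for finite time blow--up with finite energy. There a short separate argument gives a nonradial analogue of the bound of Merle and Rapha\"el \cite{MR} for the Schr\"odinger equation.

\begin{thm}\label{thm2}
Assume \eqref{range}. Let $\mu=-1$, $\vec u(0)\in\HH^s\cap\HH^1$ and $T_+<\infty$. Then
$\|u(t)\|_{\dot H^s}\ge c(d,p)|\log(T_+-t)|^{1/2}$ for all $t$ sufficiently close to $T_+$.
\end{thm}

We outline the proof of Theorem \ref{thm1}. Let $A$ bound the critical norm. Call a point a \emph{bubble} of frequency $N$ if $P_Nu$ has there at least $A^{-C}$ times the size allowed by scaling. It is enough to show that there are only $A^C$ essentially different bubbles. In the spirit of the exceptional intervals of Bourgain \cite{Bou} and Tao \cite{Tao}, we charge the bubbles to a few free waves of norm at most $A$.

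The main step bounds the number of bubbles of a given frequency by the square of a truncated energy. It uses an interaction functional of the kind introduced by Bony \cite{Bony} and in \cite{CKSTT}; see \cite{Dcrit} for a version for wave equations. Such functionals need a positive semidefinite stress--energy tensor. This fails even for free waves, as Serre observes in \cite{Serre}, and in the focusing case the potential energy also has the wrong sign. We show that both defects are negligible on every large box that contains a bubble, in every Lorentz frame. Here we use the principle that a divergence--free tensor has rank one on its one--dimensional part, for which see \cite{ADHR}. An induction over boosted boxes then gives the interaction estimate.

That estimate closes a bootstrap modeled on the long--time Strichartz estimates of Dodson \cite{Dlts,DLMM}. It follows that, where no radiation comes in, the solution is a harmless free wave plus a part with almost no energy. A virial identity and the convexity argument of Levine \cite{Lev} show that such a part can neither reach a maximal frequency nor concentrate through many scales. Compactness is used only in two covering lemmas, whose constants do not depend on $A$.

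Section 2 contains notation and linear estimates. The interaction estimate is proved in Section 3 and the long--time estimate in Section 4. Section 5 contains the rigidity arguments and the proofs of both theorems.

\section{Preliminaries}

The constants $C,c>0$ and all implicit constants depend only on $d$ and $p$, unless a subscript indicates otherwise. Put $F(u)=|u|^{p-1}u$, $W=|u|^{p-1}$ and $a=\frac2{p-1}$. Then
\[
a+s=\tfrac d2,\qquad ap=a+2,\qquad \tfrac{d-2}2<a<\tfrac{d-1}2,\qquad p<\tfrac da<p+1.
\]
We write $z=(t,x)$, $\p=(\p_t,\nabla)$, $\|\cdot\|_q$ for the norm of $L^q(\R^d)$, and $\iint_J$ for integration over $J\times\R^d$.

It suffices to prove \eqref{main} for compact $I$. Fix a solution $u$ on $I$ and a number $A\ge\sup_I\|\vec u\|_{\HH^s}$, which we may take large depending on $d,p$. The letter $J$ denotes a compact subinterval of $I$.

\subsection{Harmonic analysis}
Frequencies and rescaling factors are dyadic. The symbol of $P_{\le N}$ is radial and nonincreasing, equals $1$ for $|\xi|\le N$ and vanishes for $|\xi|\ge2N$. We set $P_N=P_{\le N}-P_{\le N/2}$, $u_N=P_Nu$, and so on. A free wave \emph{has frequency $N$} if its Fourier support lies in $\{N/4\le|\xi|\le4N\}$. The Sobolev and Bernstein inequalities give
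\begin{equation}\label{basic}
\begin{gathered}
\|u\|_{d/a}\lesssim A,\qquad \|(Nu_N,\p u_N)\|_2\lesssim AN^{1-s},\qquad\|(Nu_N,\p u_N)\|_\infty\lesssim AN^{a+1},\\
\|u_{\le N}\|_{p+1}^{p+1}\lesssim A^{p+1}N^{2-2s},\qquad\|P_NF(u)\|_2\lesssim A^pN^{2-s}.
\end{gathered}
\end{equation}
The parameters $\La,\La'$ are always at least $A^C$, with $C$ large.

\begin{defn}
A \emph{$\La$--bubble of frequency $N$} is a point of
$\Gamma_N^\La=\{z\in I\times\R^d:|u_N(z)|\ge N^a/\La\}$.
We also set $f^\La=\sum_N\min(|u_N|,N^a/\La)$. We omit $\La$ when it is clear from the context.
\end{defn}

Since $\vec u(I)$ is compact in $\HH^s$, the frequencies of the bubbles are bounded above. By \eqref{basic},
\begin{equation}\label{split}
W\lesssim f^{p-1}+A^{p-1}\sum_NN^21_{\Gamma_N}.
\end{equation}
Let $\cov_N(\Omega)$ be the least number of balls of radius $1/N$ that cover $\Omega\subset\R^{1+d}$. By \eqref{basic}, the set $\{x:|u_N(t,x)|\ge N^a/(2\La)\}$ is covered by $\La^C$ balls of radius $1/(2N)$, and it contains the slices of $\Gamma_N$ at all times within $1/(\La^2N)$ of $t$. Hence
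\begin{equation}\label{trivcov}
\cov_N\big(\Gamma_N\cap(J\times\R^d)\big)\le\La^C(1+N|J|).
\end{equation}

Let $\Sigma\subset\R^d$ be a sphere or a hyperplane, with surface measure $\sigma$. A ball of radius $r$ has $\sigma$--measure $O(r^{d-1})$, so $\|u_N\|_{L^2(\Sigma)}\lesssim N^{1/2}\|u_N\|_2\lesssim AN^{1/2-s}$. Given $\eta,\rho>0$, split the sum below where $\eta N^a\simeq c\rho^{-a}$ and apply Chebyshev's inequality to the high frequencies. This gives
\begin{equation}\label{trace}
\sigma\Big\{x\in\Sigma:\sum_N\min(|u_N|,\eta N^a)>\rho^{-a}\Big\}\lesssim A^2\eta^{(2s-1)/a}\rho^{d-1}.
\end{equation}
For $\eta=1/\La$ the right side is at most $\La^{-c}\rho^{d-1}$. For $\eta=CA$ the sum dominates $|u|$. We also recall that the kernel of $e^{\pm it|\nabla|}$, smoothly localized to frequency $1$, is bounded by
\begin{equation}\label{kernel}
C\la t\ra^{-\frac{d-1}2}\la|t|-|x|\ra^{-2d}.
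\end{equation}

\begin{lem}\label{weak}
If $\psi$ is a free wave of frequency $N$, then
$\iint_Jf^{p-1}|\p\psi|^2\lesssim\La^{-c}\log(2+N|J|)\,N\|\p\psi\|_2^2$.
\end{lem}

\begin{proof}
Rescale to $N=1$. Let $\Omega_\rho=\{f>\rho^{-a}\}$ and let $\epsilon=\La^{-c}$ be the constant from \eqref{trace}. By Schur's test, \eqref{trace} and \eqref{kernel}, the localized propagator from $L^2(\Omega_\rho(t'))$ to $L^2(\Omega_\rho(t))$ has norm $\lesssim\min(1,\epsilon\rho^{d-1}\la t-t'\ra^{-(d-1)/2})$. With $r=\epsilon^{1/(d-1)}\rho$, the $TT^*$ argument gives
\[
\iint_J1_{\Omega_\rho}|\p\psi|^2\lesssim\min(r^{d-1},r^2,|J|)\,\|\p\psi\|_2^2.
\]
Now sum over dyadic $\rho$, using $f^{p-1}\lesssim\sum_\rho\rho^{-2}1_{\Omega_\rho}$ and $\rho^{-2}=\epsilon^{2/(d-1)}r^{-2}$.
\end{proof}

Let $\phi^-$ be the free wave which has the same data as $u$ at time $\min I$.

\begin{lem}\label{past}
Let $\phi$ be the free wave with the same data as $u$ at $t_0\in I$. For $t>t_0$,
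\[
\|\p(\phi_N-\phi_N^-)(t)\|_\infty\le A^CN^{a+1}(N(t-t_0))^{-1/2}.
\]
\end{lem}

\begin{proof}
By scaling and Duhamel's formula, it suffices to show that the convolution of \eqref{kernel} with $|u(t')|^p$ is at most $A^C\la t\ra^{-3/2}$. The function $|u|^p1_{|u|>1}$ has integral $\lesssim A^{d/a}$, and $\frac{d-1}2\ge\frac32$. By \eqref{trace}, the integral of $|u|^p1_{|u|\le1}$ over a sphere of radius $r$ is at most
\[
A^C\sum_{\rho\ge1}\rho^{-a-2}\min(\rho,r)^{d-1}\lesssim A^C\la r\ra^{\max(0,d-3-a)},
\]
since $a\ne d-3$. Finally $d-3-a-\frac{d-1}2=s-\frac52<-\frac32$.
\end{proof}

\subsection{Local well--posedness}
Let $\|u\|_{Y(J)}$ be the norm of $|\nabla|^{s-3/2}\p u$ in $L^{2(d+1)/(d-1)}(J\times\R^d)$. A \emph{solution} satisfies Duhamel's formula, has $\vec u$ continuous in $\HH^s$, and has finite $S$ and $Y$ norms on compact intervals. The Strichartz estimates and the fractional chain rule give
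\begin{equation}\label{str}
\sup_J\|\vec u\|_{\HH^s}+\|u\|_{S(J)}+\|u\|_{Y(J)}\lesssim\|\vec u(\min J)\|_{\HH^s}+\|u\|_{S(J)}^{p-1}\|u\|_{Y(J)}.
\end{equation}
For this estimate, local existence, and persistence of $\HH^1$ regularity in all dimensions, see \cite{LS} and \cite[Section 2]{KSV}.

\begin{lem}\label{Slem}
If there is no bubble of frequency $>1$ on $J$, then $\|u\|_{S(J)}+\|u\|_{Y(J)}\le A^C(1+|J|)$.
\end{lem}

\begin{proof}
Let $u^*$ be the Hardy--Littlewood maximal function of $|\nabla|^{s-1/2}u$, and let $\theta=\frac{2a}{d-1}<1$. Then
\[
|u_{>1}|\lesssim\sum_N\min(N^a/\La,N^{1/2-s}u^*)\lesssim\La^{\theta-1}(u^*)^\theta.
\]
Together with \eqref{basic} this gives $\|u\|_{S(J')}\lesssim A|J'|^{a/(d+1)}+\La^{\theta-1}\|u\|_{Y(J')}^\theta$ for $J'\subset J$. If $|J'|\le A^{-C}$, then \eqref{str} and a continuity argument bound both norms on $J'$ by $CA$. Sum over such intervals.
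\end{proof}

\subsection{Weighted norms}
Let $W_y=W(t,x+y)$, $\delta_yu=u(t,x+y)-u(t,x)$ and $\omega_N(y)=N^d\la Ny\ra^{-d-3}$. Define
\begin{gather*}
\overline W_N=\int\omega_N(y)(W+W_y)\,dy,\qquad H_N=\int\omega_N(y)(W+W_y)|\delta_yu|^2dy,\\
\NN_N(J)=\iint_JN^2H_N+\overline W_N|\p u_{\le N}|^2.
\end{gather*}
The quantity $\NN_N(J)$ is additive in $J$. We have $|\delta_yF(u)|+|\delta_yu|^p\lesssim(W+W_y)|\delta_yu|$ and $|u-u_{\le N}|\lesssim\int\omega_N|\delta_yu|\,dy$, and the kernel of $P_N$ has mean zero. The inequalities of Jensen and H\"older therefore give
\begin{equation}\label{nonlin}
|P_NF(u)|+|P_{\le N}F(u)-F(u_{\le N})|\lesssim(\overline W_NH_N)^{1/2},\qquad
\overline W_N\lesssim\big(|u_{\le N}|^{p+1}+H_N\big)^{\frac{p-1}{p+1}}.
\end{equation}
Next put
\[
X_N[\psi]=\sup_y\|W_y^{1/2}\p\psi_N\|_{L^2(J\times\R^d)},\qquad X_N=X_N[u],\qquad Z_K=\sum_N\min(1,K/N)X_N.
\]
We display the interval $J$ when necessary. For all $y,y'$ we have $\|W_{y'}^{1/2}\delta_yu_N\|_{L^2}\lesssim\min(|y|,1/N)X_N$. Hence
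\begin{equation}\label{NZ}
\NN_K\lesssim Z_K^2,\qquad\text{and clearly}\qquad\min(1,K/N)Z_N\le Z_K.
\end{equation}
From $\|W\|_{d/2}\lesssim A^{p-1}$ and the H\"older and Bernstein inequalities,
\begin{equation}\label{Xtriv}
X_N^2\lesssim A^{p+1}|J|N^{4-2s},\qquad X_N\lesssim N^{3/2-s}\|u\|_{S(J)}^{1/a}\|u\|_{Y(J)}.
\end{equation}
So $Z_K(J)$ is finite, is continuous in the endpoints of $J$, and tends to $0$ with $|J|$.

\begin{lem}\label{duh}
Let $T\ge2$. Suppose that $\iint_JW|\p\psi|^2\le kN\|\p\psi\|_2^2$ for all free waves $\psi$ of frequency $N$. If $\phi$ is the free wave with the data of $u$ at $\min J$, then
\[
X_N[\phi]\lesssim k^{1/2}AN^{3/2-s},\qquad X_N[u-\phi]\lesssim\big(k\log(2+NT|J|)+A^{p-1}/T\big)\NN_N^{1/2}.
\]
\end{lem}

\begin{proof}
The hypothesis passes to $W_y$ and to $\overline W_N$ by translating $\psi$. This gives the first bound. By \eqref{nonlin}, $P_NF(u)=\overline W_N^{1/2}G$ with $\|G\|_{L^2}\lesssim\NN_N^{1/2}/N$. So we must estimate, on $L^2(J\times\R^d)$, operators with kernel
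\[
1_{t'<t}\,W_y^{1/2}(t)\,e^{\pm i(t-t')|\nabla|}\widetilde P_N\,\overline W_N^{1/2}(t'),
\]
where $\widetilde P_N$ is a multiplier of order zero at frequency $N$. As in \cite{CK}, decompose $\{t'<t\}$ into dyadic squares, stopping at side $1/(NT)$. On each square the operator factors through $L^2(\R^d)$ and has norm $\lesssim kN$. Squares of the same size have disjoint projections, so each of the $O(\log(2+NT|J|))$ generations has norm $\lesssim kN$. For fixed $t,t'$ the kernel has norm $\lesssim A^{p-1}N^2$. So the remaining strip along the diagonal contributes $\lesssim A^{p-1}N/T$.
\end{proof}

\section{An Interaction Estimate for Bubbles}

The goal of this section is the following estimate. When $N=1$, the factor $K^{4-4s}$ in it is the square of the energy available at frequencies up to $K$.

\begin{ppn}\label{inter}
For each $\alpha\in(0,1)$ there is $C_\alpha\ge1$ with the following property. Let
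$\La'\ge\La\ge\max(A^{C_\alpha},\log(2+K|J|))$. Assume that $\NN_K(J)\le K^{3-2s}$ and that there is no $\La$--bubble of frequency $>K\La^{-C_\alpha}$ on $J$. Let $\psi$ be a free wave with $\|\vec\psi\|_{\HH^s}\le A$ and $\|\p\psi\|_2\lesssim AK^{1-s}$. Then for $N\le K(\La')^{-C_\alpha}$ the set $\Gamma=\Gamma_N^{\La'}\cap(J\times\R^d)$ satisfies
\[
\cov_N(\Gamma)+N^{2s-1}\int_\Gamma|\p\psi|^2dz\le(\La')^{C_\alpha}(1+N|J|)^\alpha(K/N)^{4-4s}.
\]
\end{ppn}

\subsection{Bubbles vary in every null direction}
We identify a vector with the corresponding directional derivative.

\begin{lem}\label{ell}
There is $C_*$ such that the following holds with $R_\La=\La^{C_*}$. Suppose that $z_0\in\Gamma_1$, that $\{|z-z_0|\le R_\La\}\subset I\times\R^d$, and that $K\ge R_\La$. Then for every $\ell=(1,\omega)$ with $|\omega|=1$,
\[
\int_{|z-z_0|\le R_\La}|\ell u_{\le K}|^2dz\ge R_\La^{-1}.
\]
\end{lem}

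\begin{proof}
Assume the contrary. We may take $z_0=0$ and $\ell=\p_t+\p_1$. Write $x=(x_1,x')$ and $\underline\ell=\p_t-\p_1$, so that the equation reads $\Delta'u=\mu F(u)+\underline\ell\ell u$. We will choose first a large power $R$ of $\La$, then a large negative power $\delta$ of $R$, and then $C_*$. Call a quantity \emph{negligible} if it is $O(R^C\delta^c)$. Suppose that two functions are bounded by $R^C$ in $L^{d/a}$ on a ball of radius $O(R)$, and that their difference is negligible in $L^1$. By interpolation it is negligible in $L^q$ for each fixed $q<d/a$, and the images of the two functions under $F$ differ negligibly in $L^1$.

\emph{Step 1: reduction to a hyperplane.}
Mollify $u$ in spacetime at scale $\delta$, and let $v$ be the restriction of the result to $t=0$. By \eqref{basic}, $\|u(\cdot+z)-u\|_{L^\infty_tL^2_x}\lesssim A|z|^s$. Splitting $u=u_{\le K}+u_{>K}$, we see that the mollification of $\underline\ell\ell u$ is at most $\delta^{-C}(R_\La^{-1/2}+AK^{-s})\le\delta$ for $t=0$, $|x|\le3R$. Hence $\Delta'v-\mu F(v)$ is negligible in $L^1(|x|\le3R)$.

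Since $|P_1v(0)|\ge1/(2\La)$ and $\|v\|_{d/a}\lesssim A$, we have $\int_{|x|\le\La}|v|\gtrsim1/\La$. The trace theorem gives $\|v(x_1,\cdot)\|_{L^{(d-1)/a}}\lesssim A$ for every $x_1$. So $\int_{|x'|\le\La}|v|\,dx'\gtrsim\La^{-2}$ for a set of $x_1\in[-\La,\La]$ of measure at least $\La^{-C}$. By Chebyshev's inequality we can fix such an $x_1$ for which, in addition, $\|v(x_1,\cdot)\|_{L^{d/a}}\le\La^C$ and $\Delta'v-\mu F(v)$ is negligible in $L^1(|x'|\le2R)$. From now on we work on this copy of $\R^{d-1}$.

\emph{Step 2: regularization.}
Let $D_j=\{|x'|<(1+2^{-j})R\}$, $U_0=v$, and
\[
U_{j+1}=v+(\Delta')^{-1}\big[1_{D_j}(\mu F(U_j)-\Delta'v)\big].
\]
Then $\Delta'U_{j+1}=\mu F(U_j)$ in $D_j$. Suppose that $U_j-v$ is negligible in $L^1(D_j)$ and that $\|U_j\|_{L^q(D_j)}\le R^C$ for some $q\in[d/a,\infty)$. Then $U_{j+1}-v$ is negligible in $L^1(D_j)$, and interior regularity bounds $U_{j+1}$ by $R^C$ in $W^{2,q/p}(D_{j+1})$. As $\frac{p-1}q\le\frac2d$, Sobolev embedding lowers $1/q$ by $\frac2{d-1}-\frac2d$ at each step. After boundedly many steps we obtain a function $U\in W^{2,2}(|x'|\le R)$, with $C^1$ norm at most $R^C$, such that $U-v$ and $\Delta'U-\mu F(U)$ are negligible in $L^1$. In particular
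\begin{equation}\label{Ubd}
\|U\|_{L^{(d-1)/a}}\lesssim A,\qquad\int U^2\lesssim A^2R^{2s-1},\qquad\int_{|x'|\le\La}|U|^{p+1}\ge\La^{-C}.
\end{equation}

\emph{Step 3: the Pohozaev identity.}
Divide $\{R/2\le|x'|\le R\}$ into $\lceil\La^{(d-1)/a}\rceil$ annuli of equal width. On one of them $\|U\|_{L^{(d-1)/a}}\lesssim A/\La$. Let $\zeta$ be a cutoff to this annulus which equals $1$ on its middle third. The H\"older and Sobolev inequalities give $\int\zeta^2|U|^{p+1}\le\frac12\int|\nabla(\zeta U)|^2$. Testing the equation with $\zeta^2U$, we find that the integral of $|\nabla U|^2+|U|^{p+1}$ over the middle third is at most $\La^CR^{2s-3}$. Now test with $\chi\,(x'\cdot\nabla U+\frac{d-3}2U)$, where $\chi$ decreases from $1$ to $0$ across the middle third. The result is
\[
\Big(\frac{d-1}{p+1}-\frac{d-3}2\Big)\int\chi|U|^{p+1}\le\La^CR^{2s-3}.
\]
The coefficient is positive because $p+1<\frac{2d}{d-2}$. For a large enough power $R$ this contradicts \eqref{Ubd}.
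\end{proof}

\subsection{The stress--energy tensor on boosted boxes}\label{tensor}
Let $g$ be the Minkowski metric of signature $(-,+,\dots,+)$. The operations $\tr$, $\dv$ and $\Box=-\p_t^2+\Delta$ refer to $g$, and $\ell^\flat=g(\ell,\cdot)$. Fix a basis $\ell_0,\dots,\ell_d$ of null vectors of the form $(1,\omega)$. Fix $J$, $K$ and a free wave $\psi$ with $\|\vec\psi\|_{\HH^s}\le A$, and put
\[
w=u_{\le K},\qquad V=|w|^{p+1},\qquad H=H_K,\qquad\EE=\Box w-\mu F(w)=\mu\big(P_{\le K}F(u)-F(w)\big).
\]
The stress--energy tensor of $w$ has divergence $\EE\,dw$, which we cancel by adding null rays. Write $\EE\,dw=\sum_j\EE_j\ell_j^\flat$, extend $\EE_j$ and $H$ by zero outside $J\times\R^d$, and let
\[
q_j(z)=\int_0^\infty\big(\EE_j^+(z+r\ell_j)+\EE_j^-(z-r\ell_j)\big)dr+K\int_\R H(z+r\ell_j)\,dr.
\]
Then $q_j\ge0$ and $\ell_jq_j=-\EE_j$. By \eqref{nonlin},
\begin{equation}\label{dust}
\iint_J|\EE||\p w|+\sup_t\int q_j\,dx\lesssim\NN_K(J)/K.
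\end{equation}
Define
\[
Q=dw\otimes dw+d\psi\otimes d\psi+\sum_jq_j\,\ell_j^\flat\otimes\ell_j^\flat,\qquad
\Theta=Q-\Big(\frac12\tr Q+\frac\mu{p+1}V\Big)g.
\]
In the interior of $J\times\R^d$ we have
\begin{equation}\label{struct}
Q\ge0,\qquad\dv\Theta=0,\qquad\tr Q+\mu V=\tfrac12\Box(w^2+\psi^2)-w\EE.
\end{equation}

A future unit timelike vector $n$ defines a Euclidean norm $|z|_n^2=g(z,z)+2g(z,n)^2$. The trace of $Q$ in this norm is $|Q|_n=\tr Q+2Q(n,n)$. A \emph{box} with \emph{frame} $n$ and \emph{size} $\tau$ is a set $B=\{|z-z_0|_n\le\tau\}$, and $\theta B$ is the concentric box of size $\theta\tau$. After a spatial rotation,
\begin{equation}\label{frame}
n=\tfrac12(\gamma\ell+\gamma^{-1}\underline\ell),\qquad\ell=\p_t+\p_1,\quad\underline\ell=\p_t-\p_1,\quad\gamma\ge1.
\end{equation}
Then $B$ is an ellipsoid with semiaxes $\gamma\tau$ along $\ell$, $\tau$ in the $x'$ directions, and $h=\tau/\gamma$ along $\underline\ell$. We call $h$ the \emph{thickness}. For $|\omega|=1$ we have $\gamma^{-1}\le|g((1,\omega),n)|\le\gamma$, and $\ell$ attains the lower bound. All boxes are taken inside $J\times\R^d$. With $n$ the frame of $B$, we set
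\[
d\nu=(|Q|_n+V)\,dz,\qquad m(B)=\nu(B)/\tau.
\]

We need two estimates on a box. The first is a flux bound: for every null vector $\xi$ and every interval $\mathcal I\subset\R$,
\begin{equation}\label{flux}
\int_{\frac12B\cap\{g(\xi,z)\in\mathcal I\}}Q(\xi,\xi)\lesssim\frac{|\mathcal I|}\tau\int_B|\Theta(\xi,\cdot)|_n\lesssim|\mathcal I|\,|g(\xi,n)|\,m(B).
\end{equation}
To prove it, test $\dv\Theta(\xi,\cdot)=0$ with $\chi(z)\vartheta(g(\xi,z))$, where $\chi$ is a cutoff to $B$, $\vartheta'=1_{\mathcal I}$ and $0\le\vartheta\le|\mathcal I|$. Then use $\Theta(\xi,\xi)=Q(\xi,\xi)\ge0$.

The second concerns the last identity in \eqref{struct}. We call $B$ \emph{$\delta$--balanced} if
\[
\Big|\int\chi\,(\tr Q+\mu V)\Big|\le\delta\,\big(\sup|\chi|+\tau^2\sup|\Box\chi|\big)\,\nu(B)
\]
for all smooth $\chi$ supported in $\frac12B$. A box has duration $O(\gamma\tau)$, and its time slices have measure $O(\tau^d)$. So H\"older's inequality gives
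\begin{equation}\label{L2box}
\tau^{-2}\int_B(w^2+\psi^2)\lesssim A^2\gamma\tau^{2s-1}\le A^2\tau\gamma h^{2s-2}.
\end{equation}
For some $j$ we have $\lambda:=|g(\ell_j,n)|\gtrsim1$, and $z+r\ell_j\in B$ whenever $z\in\frac12B$ and $|r|\le c\tau/\lambda$. Hence $\nu(B)\ge\lambda^2\int_Bq_j\gtrsim K\tau\int_{\frac12B}H$. Also $|w\EE|\lesssim H^{1/2}(V+H)^{1/2}$ by \eqref{nonlin}. Therefore, if $Kh\ge1$,
\begin{equation}\label{bal}
B\text{ is $\delta$--balanced with }\quad\delta\lesssim A^2\gamma h^{2s-2}/m(B)+(Kh)^{-1/2}.
\end{equation}

\begin{lem}\label{heavy}
Let $K\ge R_\La$ and $h\ge8R_\La$, and suppose that $\Omega=\Gamma_1\cap\frac14B$ is not empty. Then $m(B)\ge\La^{-C}\gamma$, the box $B$ is $\La^Ch^{-c}$--balanced, and
\[
\cov_1(\Omega)\le\La^C\gamma^{-2}\nu(B),\qquad\cov_1(\Omega)+\int_\Omega|\p\psi|^2\le\La^Ch\,m(B)^2.
\]
\end{lem}

\begin{proof}
Let $R=R_\La$, and let $z_1,\dots,z_k$ be a maximal $2R$--separated subset of $\Omega$. The balls $|z-z_i|\le2R$ cover $\Omega$ and lie in $\frac12B$. Take $\ell$ from \eqref{frame}. By Lemma \ref{ell} and \eqref{flux},
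\[
R^{-1}\le\int_{|z-z_i|\le R}Q(\ell,\ell)\lesssim R\gamma^{-1}m(B).
\]
This and \eqref{bal} give the first two claims. Summing over $i$ and using $Q(\ell,\ell)\le2\gamma^{-2}|Q|_n$, we get $k\lesssim R\gamma^{-2}\nu(B)=Rh\,m(B)/\gamma$. Finally $|\p\psi|^2\lesssim\sum_jQ(\ell_j,\ell_j)$. So by \eqref{flux} the integral of $|\p\psi|^2$ over each ball is $\lesssim R\gamma\,m(B)$. Multiplying the last two bounds finishes the proof, since $m(B)\ge\La^{-C}$.
\end{proof}

\subsection{Two covering lemmas}
Both lemmas are proved by contradiction, from a sequence of $\delta_k$--balanced boxes with $\delta_k\to0$. The solution and all parameters may vary along the sequence. By a Poincar\'e transformation and a dilation we make each box the unit ball $B$, with frame $\p_t$. Both lemmas are trivial if $\nu(B)=0$, so we multiply $(Q,V)$ by a constant to get $\nu(B)=1$. A subsequence converges weakly to measures $(Q,V)$. They satisfy \eqref{flux}, and in $\{|z|<\frac12\}$ they satisfy
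\begin{equation}\label{limit}
Q\ge0,\quad V\ge0,\quad\tr Q=-\mu V,\quad\Theta=Q+\mu\kappa Vg,\quad\dv\Theta=0,\qquad\kappa=\tfrac12-\tfrac1{p+1}.
\end{equation}
There $\nu\lesssim\sum_jQ(\ell_j,\ell_j)$. Thus by \eqref{flux} the closed Euclidean balls $D(z,r)$ in this region satisfy
\begin{equation}\label{growth}
\nu(D(z,r))\lesssim r.
\end{equation}
Since $\kappa=1/(2a+2)$, the condition $\frac12<s<1$ says exactly that $d\kappa<1<(d+1)\kappa$.

\begin{lem}\label{cov1}
For each $\epsilon>0$ there is $\delta=\delta(\epsilon,d,p)>0$ with the following property. Let $B$ be $\delta$--balanced and let $G\subset\frac14B$. Suppose that $\int_{B'}V\ge\epsilon\nu(B')$ for every box $B'$ with frame $n$, center in $G$ and size at most $\tau/4$. Then $G$ is covered by finitely many sets $\frac14B_i$, where the boxes $B_i\subset\frac12B$ have frame $n$ and sizes $\tau_i\ge\delta\tau$, and
\[
\sum_i\tau_i\,m(B_i)^2\le\tfrac12\tau\,m(B)^2.
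\]
\end{lem}

\begin{proof}
Pass to the limit as above. We may assume that the closures of the sets $G_k$ converge to a compact set $G$ in the Hausdorff distance. Then $V(D(z,r))\ge\epsilon\nu(D(z,r))$ for $z\in G$ and $r<\frac14$. So $\nu$--almost every $z\in G$ is a Lebesgue point of the density $(Q_0,V_0)$ of $(Q,V)$ with respect to $\nu$, at which $V_0\ge\epsilon$.

At such a point $\Theta_0=Q_0+\mu\kappa V_0g$ has rank at least two. Otherwise $Q_0=\pm\xi^\flat\otimes\xi^\flat-\mu\kappa V_0g$ for some vector $\xi$. If $\mu=1$, this is negative on a spacelike vector orthogonal to $\xi$. If $\mu=-1$, evaluation on a timelike vector shows that the sign is $+$. Taking the trace gives $g(\xi,\xi)=(1-(d+1)\kappa)V_0<0$. Then
\[
Q_0(\xi,\xi)=g(\xi,\xi)(1-d\kappa)V_0<0,
\]
which is again impossible.

It follows that $\nu(D(z,r))/r\to0$ at such a point. If not, then by \eqref{growth} some sequence of the measures $r^{-1}\nu(z+r\,\cdot)$ converges to a measure $\nu_0\ne0$ of at most linear growth, with $\dv(\Theta_0\nu_0)=0$. This equation makes $\nu_0$ invariant under a two--dimensional space of translations, which contradicts linear growth.

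Let $\{z_i\}$ be a maximal $r/8$--separated subset of $G$, and let $B_i=D(z_i,r)$. By \eqref{growth} and dominated convergence,
\[
\sum_i\frac{\nu(B_i)^2}r\lesssim\int_{\dist(z,G)\le r}\frac{\nu(D(z,2r))}r\,d\nu(z)\longrightarrow0\qquad(r\to0).
\]
Fix $r$ so that the left side is below $\frac14$. For large $k$ the sets $\frac14B_i$ cover $G_k$, and $\limsup_k\nu_k(B_i)\le\nu(B_i)$. So this family satisfies the conclusion for large $k$, a contradiction.
\end{proof}

\begin{lem}\label{cov2}
For each $\alpha>0$ there is $\delta=\delta(\alpha,d,p)>0$ with the following property. Let $B$ be $\delta$--balanced, and let $\int_{\frac12B}V\le\delta\nu(B)$. Then $\frac14B$ is covered by finitely many sets $\frac14B_i$, where the boxes $B_i\subset\frac12B$ have thickness at least $\delta h$, and
\[
\sum_i\tau_i^\alpha m(B_i)^2\le\tau^\alpha m(B)^2.
\]
\end{lem}

\begin{proof}
In the limit, $V=0$ and $Q$ is divergence free in $\{|z|<\frac12\}$, with values in the cone $\mathcal D$ of nonnegative forms of trace zero. It suffices to cover $\frac14B$ by the quarters of finitely many boxes in this region with $\sum\tau_i^\alpha m(B_i)^2<1$. Indeed, this inequality then holds for large $k$. Moreover each $B_i$ contains a translate of $\delta_kB$ for large $k$, which gives the thickness bound in the original coordinates.

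Every $Q_0\in\mathcal D$ is a sum of squares of null covectors. To see this, choose an orthonormal basis $\{v_j\}$ in which the traceless matrix $Q_0^{1/2}g^{-1}Q_0^{1/2}$ has zero diagonal, and take the covectors $Q_0^{1/2}v_j$. Consequently $Q_0(\xi,\xi')\ge0$ and $|Q_0(\xi,\cdot)|_n\lesssim Q_0(\xi,n)$ for future causal vectors $\xi,\xi'$.

For a box $B'$ with frame $n$ and size $\tau$, define
\[
e=\frac1\tau\int_{B'}Q(n,n)=\frac{m(B')}2,\qquad b=\min_\xi\frac1\tau\int_{B'}Q(n,\xi),\qquad\Psi(B')=\tau^\alpha e\,(b+re).
\]
The minimum is over null $\xi$ with $g(\xi,n)=-1$, so $b$ is the energy minus the length of the momentum. The small constant $r$ is chosen below. We claim that $\frac14B'$ is covered by the quarters of finitely many boxes $B_i\subset\frac12B'$ with
\begin{equation}\label{halve}
\sum_i\Psi(B_i)\le\tfrac12\Psi(B').
\end{equation}
Since $\tau^\alpha m^2\le4\Psi/r$, the lemma follows by iterating \eqref{halve}, starting from any finite cover by small balls.

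To prove the claim, normalize $B'$ to be the unit ball, with $e=1$. Let $\gamma$ be a large constant depending on $\alpha$.

\emph{Case 1: $b\le\gamma^{-4}$.}
Rotate so that $\ell=\p_t+\p_1$ attains the minimum, and put $n'=\frac12(\gamma\ell+\gamma^{-1}\underline\ell)$. Take boxes $B_i$ with frame $n'$, size $1/(4\gamma)$, centers in $\frac14B'$ and bounded overlap, whose quarters cover $\frac14B'$. On each $B_i$ the function $g(\ell,z)$ varies by $O(\gamma^{-2})$. Since $\int_{B'}|Q(\ell,\cdot)|\lesssim b$, the first inequality in \eqref{flux} gives $\int_{B_i}Q(\ell,\ell)\lesssim\gamma^{-2}b$. Using $\xi=\gamma\ell$ in the definition of $b_i$, we get
\[
b_i\lesssim\gamma\int_{B_i}\big(\gamma^2Q(\ell,\ell)+Q(\underline\ell,\ell)\big)\lesssim\gamma b,\qquad
\sum_ie_i\lesssim\gamma\int_{B'}Q(n',n')\lesssim\gamma(\gamma^2b+\gamma^{-2})\lesssim\gamma^{-1}.
\]
Hence $\sum\Psi(B_i)\lesssim\gamma^{-\alpha}(b+r)$. We fix $\gamma$, independently of $r$, so that \eqref{halve} holds.

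\emph{Case 2: $b>\gamma^{-4}$.}
Take balls $B_i$ of radius $r$, with centers in $\frac14B'$ and bounded overlap, whose quarters cover $\frac14B'$. By \eqref{flux} we have $e_i\lesssim1$, so $\sum e_i^2\lesssim1/r$. We show that $\sum e_ib_i\lesssim1$.

Let $\chi$ be a cutoff to $B'$ which equals $1$ on $\frac12B'$. Let $P$ be the convolution of $\chi Q$ with a nonnegative mollifier at scale $r$ which is $\gtrsim r^{-d-1}$ on $|z|\le2r$. Then $P$ is smooth, compactly supported and $\mathcal D$--valued, and $\|\dv P\|_{L^1}\lesssim1$. Hence $\sup_t\int|P|\,dx\lesssim1$. Raise the indices of $P$, put $\varrho(x)=(r^2+|x|^2)^{1/2}$, and integrate in time the derivative of
$\iint\p_j\varrho(x-y)P^{0j}(t,x)P^{00}(t,y)\,dx\,dy$. After symmetrizing in $x$ and $y$ we obtain
\[
\iiint\p_j\p_k\varrho(x-y)\big[P^{jk}(x)P^{00}(y)+P^{00}(x)P^{jk}(y)-2P^{0j}(x)P^{0k}(y)\big]dx\,dy\,dt\lesssim1.
\]
The integrand is bilinear in $P(x)$ and $P(y)$. If these are the squares of the null vectors $(1,\omega)$ and $(1,\omega')$, it equals $\p_j\p_k\varrho\,(\omega-\omega')^j(\omega-\omega')^k$. This is nonnegative, and it is $\gtrsim(1-\omega\cdot\omega')/r$ for $|x-y|\le2r$. On $B_i$ we have $P-cr^{-d-1}\int_{B_i}Q\in\mathcal D$. So the triples with $(t,x),(t,y)\in B_i$ contribute at least
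\[
c\,r^{2d+1}\cdot r^{-1}\cdot r^{-2d-2}\cdot r^2\big(e_i^2-(e_i-b_i)^2\big)\ge c\,e_ib_i.
\]
Thus $\sum e_ib_i\lesssim1$ and $\sum\Psi(B_i)\lesssim r^\alpha$. Since $\Psi(B')\ge\gamma^{-4}$, \eqref{halve} holds for small $r$.
\end{proof}

\subsection{The potential energy is negligible}

\begin{lem}\label{pot}
For each $\epsilon>0$ there is $C_\epsilon$ with the following property. Let $\La\ge\max(A^{C_\epsilon},\log(2+K|J|))$, and suppose that there is no bubble of frequency $>K/R_\La$ on $J$. Then every box satisfies
\[
\int_{\frac12B}V\le\epsilon\nu(B)+\La^{C_\epsilon}\tau\gamma h^{2s-2}.
\]
\end{lem}

\begin{proof}
We can cover $\frac12B$ by the quarters of $O(1)$ boxes of size $\tau/2$ and frame $n$ inside $B$. So it suffices to bound $\int_{\frac14B}V$, with $C\epsilon$ in place of $\epsilon$. Let $N_*\simeq\La^{C_3}/h$, where $C_3=C_3(\epsilon)$ is chosen last. If $N_*>K$, the claim follows from \eqref{basic}. Otherwise let $\Gamma=\bigcup_{N\ge N_*}\Gamma_N$. Then
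\[
V\lesssim f^{p-1}w^2+|u_{<N_*}|^{p+1}\ \text{ off }\Gamma,\qquad
V\lesssim f^{p-1}w^2+A^{p+1}\sum_{N\ge N_*}N^{2a+2}1_{\Gamma_N}\ \text{ on }\Gamma.
\]
By \eqref{basic}, $\int_B|u_{<N_*}|^{p+1}\le\La^{C_\epsilon}\tau\gamma h^{2s-2}$. Use the coordinates \eqref{frame}. On each plane where $t$ and $x_1$ are constant, \eqref{trace} bounds $f^{p-1}$ by $\La^{-c}$ in $L^{(d-1)/2,\infty}$. Apply there the H\"older and Sobolev inequalities in Lorentz spaces to a cutoff of $w$. This gives
\[
\int_{\frac14B}f^{p-1}w^2\lesssim\La^{-c}\int_B\big(|\nabla'w|^2+\tau^{-2}w^2\big),
\]
which is acceptable by $|\nabla'w|^2\le|Q|_n$ and \eqref{L2box}. It remains to treat $\Gamma$.

By Lemma \ref{heavy}, rescaled, $N^{2a+2}|\Gamma_N\cap\frac14B|\le\La^C\gamma^{-2}\nu(B)$ for $N\ge N_*$. Only $O(\La)$ values of $N$ occur. This finishes the proof if $\gamma\ge\La^{C_1}$, with $C_1=C_1(\epsilon)$ large.

Now let $\gamma<\La^{C_1}$. Let $G$ be the set of $z\in\frac14B$ such that $\int_{B'}V\ge\epsilon\nu(B')$ for all boxes $B'$ with center $z$, frame $n$ and size at most $\tau/4$. The Besicovitch covering theorem gives $\int_{\frac14B\setminus G}V\lesssim\epsilon\nu(B)$.

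Fix $N\ge N_*$, take $\delta$ from Lemma \ref{cov1}, and put $r_N=\La^{C_2}/N$. If $C_2=C_2(\epsilon)$ is large, Lemma \ref{heavy} shows that every box with frame $n$ and size at least $r_N$ whose quarter meets $\Gamma_N$ is $\delta$--balanced. Starting from $B$, apply Lemma \ref{cov1} repeatedly to the part of $G\cap\Gamma_N$ in the quarter of the current box. Discard a box if its quarter misses $G\cap\Gamma_N$, and stop when its size is below $r_N$. Define $\beta>0$ by $\delta^{-\beta}=2$. We obtain a cover of $G\cap\Gamma_N$ by sets $\frac14B_i$ with
\[
\delta r_N\le\tau_i<r_N,\qquad\sum_i\tau_i^{1-\beta}m(B_i)^2\le\tau^{1-\beta}m(B)^2.
\]
By Vitali's lemma we pass to a subfamily such that the $\frac14B_i$ are disjoint and the $B_i$ still cover. By \eqref{trivcov} and $\gamma<\La^{C_1}$, this subfamily has at most $\La^{C'}N\tau$ members. Here and below $C'$ depends on $\epsilon$ but not on $C_3$. The Cauchy--Schwarz inequality gives
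\[
\nu(G\cap\Gamma_N)\le\Big(\sum_i\tau_i^{1+\beta}\Big)^{1/2}\Big(\sum_i\tau_i^{1-\beta}m(B_i)^2\Big)^{1/2}\le\La^{C'}(N\tau)^{-\beta/2}\nu(B).
\]
The sum over $N\ge N_*$ is at most $\epsilon\nu(B)$ if $C_3$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inter}]
Rescale to $N=1$. The set function $\Phi(\Omega)=\cov_1(\Gamma\cap\Omega)+\int_{\Gamma\cap\Omega}|\p\psi|^2$ is subadditive. Take $\delta$ from Lemma \ref{cov2}, and let $h_0$ be a large power of $\La'$, depending on $\alpha$. We claim that
\begin{equation}\label{tree}
\Phi(\tfrac14B)\le(\La')^Ch_0\,\tau^\alpha m(B)^2\qquad\text{whenever }h\ge\delta h_0.
\end{equation}
We may assume that $\frac14B$ meets $\Gamma$. If $h\le h_0$, then \eqref{tree} follows from Lemma \ref{heavy} with $\La'$ in place of $\La$. If $h>h_0$, the same lemma shows that $B$ is $\delta$--balanced and that $m(B)\ge(\La')^{-C}\gamma$. Lemma \ref{pot} with $\epsilon=\delta/2$ then gives $\int_{\frac12B}V\le\delta\nu(B)$. So Lemma \ref{cov2} applies. It produces boxes with thickness in $[\delta h,h/2]$, and \eqref{tree} follows by induction.

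By \eqref{basic}, \eqref{dust} and the hypotheses, $\sup_t\int(|Q|_{\p_t}+V)\,dx\lesssim E_K:=A^{p+1}K^{2-2s}$. For each dyadic $\tau\in[h_0,|J|]$, cover the region $2\tau\le\dist(t,\p J)\le4\tau$ by the quarters of boundedly overlapping Euclidean balls of radius $\tau$. These balls satisfy $\sum m(B)\lesssim E_K$, so by \eqref{tree} the region contributes $\lesssim(\La')^Ch_0\tau^\alpha E_K^2$. Sum over $\tau$. The remaining times are within $4h_0$ of $\p J$, and by \eqref{trivcov} they contribute at most $(\La')^Ch_0E_K$.
\end{proof}

\section{A Long--Time Estimate Above the Highest Bubble}

From now on $\La$ and a large number $T$ satisfy
\begin{equation}\label{adm}
\La\ge A^{C_0},\qquad\La\ge(\log T)^{C_0},\qquad T\ge\La^{C_0}.
\end{equation}
For large $C_0$, a factor $\La^{-c}$ absorbs fixed powers of $A$ and $\log T$, and a factor $T^{-c}$ absorbs fixed powers of $\La$.

\begin{ppn}\label{long}
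Let $\alpha\in(0,1)$, and let $C_0$ be large depending on $\alpha,d,p$. Suppose that $|J|\le2T$ and that there is no bubble of frequency $>1$ on $J$. Let $\phi$ be the free wave with the data of $u$ at $\min J$. Then for $T^\alpha\le K_0\le K\le T^2$,
\begin{gather}
\NN_K(J)\le K^{3-2s},\label{long1}\\
Z_K(J)\lesssim K_0+\sum_{N>K_0}\min(1,K/N)\min\big(X_N[\phi],N^{3/2-s}\big).\label{long2}
\end{gather}
\end{ppn}

\begin{proof}
By \eqref{Xtriv} and Lemma \ref{Slem}, there is $C_4=C_4(d,p)>2$ such that
\begin{equation}\label{tails}
\sum_{N<1/T}X_N+T^2\sum_{N>T^{C_4}}X_N/N\le1.
\end{equation}
So only $O(\log T)$ frequencies matter. Put $L=T^{\alpha(2s-1)/10}$. We use Proposition \ref{inter} with $\La'=\La$, and with its exponent $\alpha'$ so small that $\La^{C_{\alpha'}}(1+2T)^{\alpha'}\le L^{s-1/2}$ for large $C_0$.

\emph{Step 1: the perturbative regime.}
Let $J'\subset J$ and $1/T\le N\le T^2$. Suppose that $\NN_N(J')\le N^{3-2s}$ and that $J'$ has no bubble of frequency $>N/L$. Let $\phi'$ be the free wave with the data of $u$ at $\min J'$. We claim that on $J'$
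\begin{equation}\label{pert}
X_{N'}[\phi']\le\La^{-c}(N')^{3/2-s},\qquad X_{N'}[u-\phi']\le\La^{-c}\NN_{N'}^{1/2}\qquad(N\le N'\le T^{C_4}).
\end{equation}
Let $\psi$ be a free wave of frequency $N'$ with $\|\p\psi\|_2=N^{1-s}$. Proposition \ref{inter} on $J'$, with $N$ in the role of $K$, gives
\[
\sum_MM^2\iint_{J'}1_{\Gamma_M}|\p\psi|^2\le L^{s-1/2}N^{4-4s}\sum_{M\le N/L}M^{2s-1}\lesssim L^{1/2-s}N\|\p\psi\|_2^2.
\]
By \eqref{split} and Lemma \ref{weak}, the hypothesis of Lemma \ref{duh} holds at frequency $N'$ with $k=\La^{-c}$. This proves \eqref{pert}.

\emph{Step 2: the bootstrap.}
By \eqref{NZ} there is $c_*>0$ such that
\begin{equation}\label{boot}
Z_K(J)\le c_*K^{3/2-s}
\end{equation}
implies $\NN_N(J)\le K^{3-2s}$ for all $N\le K$. We show that \eqref{boot} implies the same bound with $c_*/2$. Continuity in the right endpoint of $J$ then proves \eqref{boot}, and hence \eqref{long1}.

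For $K\le N\le T^{C_4}$, Step 1 on all of $J$ and \eqref{NZ} give $(K/N)X_N\lesssim\La^{-c}K^{3/2-s}$.

Let $1/T\le N<K$. By Proposition \ref{inter}, the bubbles on $J$ of a given frequency $M\le1$ lie in $L(K/M)^{4-4s}$ balls of radius $1/M$. So the times of all bubbles of frequency $>N/L$ lie in $k\lesssim L^4(K/N)^{4-4s}$ open intervals of length $1/N$. We can take $k=0$ if $N\ge L$. Since $L^{10}\le K^{2s-1}$,
\[
kN^{3-2s}\lesssim L^5K^{4-4s}\le L^{-5}K^{3-2s}.
\]
By \eqref{Xtriv}, each of these intervals contributes $\lesssim A^{p+1}N^{3-2s}$ to $X_N^2$. As $\NN_N$ is additive, the rest of $J$ splits into at most $k+1+(K/N)^{3-2s}$ intervals to which Step 1 applies. Each of them contributes $\lesssim\La^{-2c}N^{3-2s}$. Thus $X_N\lesssim\La^{-c}K^{3/2-s}$.

Summing over $N$ and using \eqref{tails}, we get $Z_K\le1+C\La^{-c}(\log T)K^{3/2-s}$, as required.

\emph{Step 3: proof of \eqref{long2}.}
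By Step 2, $Z_{K_0}\lesssim K_0$, and Step 1 applies on $J$ with $N=K_0$. For $K_0<N\le T^{C_4}$ it gives $X_N[\phi]\le N^{3/2-s}$ and $\min(1,K/N)X_N[u-\phi]\lesssim\La^{-c}Z_K$. Sum over $N$, use \eqref{tails}, and absorb the term $C\La^{-c}(\log T)Z_K$.
\end{proof}

\section{Rigidity and Proofs of the Theorems}

\subsection{Vanishing of the energy without incoming radiation}

\begin{ppn}\label{zero}
Assume \eqref{adm} with $C_0=C_0(d,p)$ large. Let $J=[-T,t_1]\subset I$ with $0\le t_1\le T$. Suppose that $J$ has no bubble of frequency $>1$, and that
\begin{equation}\label{norad}
\|\p\phi_N^-\|_{L^\infty(J\times\R^d)}\le T^{-1}N^{a+1}\qquad(T^{-1}\le N\le T).
\end{equation}
Then there are $K\ge T^c$ and a free wave $\varphi$ with $\|\vec\varphi\|_{\HH^s}\le A$ such that, for $t\in J_1=[-T/4,t_1]$ and all dyadic $\lambda$,
\begin{gather}
\NN_K(J_1)\lesssim K^{1/2},\qquad\|\varphi(t)\|_{p+1}+\|\p\varphi(t)\|_\infty\le T^{-c},\label{z1}\\
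\Big|\frac12\|\p(u_{\le K}-\varphi)(t)\|_2^2+\frac\mu{p+1}\|u_{\le K}(t)\|_{p+1}^{p+1}\Big|\le T^{-c},\label{z2}\\
\|P_{>\lambda}\varphi(t)\|_2\lesssim\sum_{N\ge\lambda}N^{-1}\|\p u_N(0)\|_2+(\lambda K)^{-1}.\label{z3}
\end{gather}
\end{ppn}

\begin{proof}
\emph{Step 1: a quiet period.}
Let $c_1=\frac1{10d}$, $\alpha_1=\frac{c_1(2s-1)}{10}$ and $\La'=T^{\alpha_1/C_{\alpha_1}}$. Write $\Gamma_M'=\Gamma_M^{\La'}\cap(J\times\R^d)$. For $M\le T$, \eqref{long1} allows us to apply Proposition \ref{inter} with exponent $\alpha_1$ and $K\simeq T^{\alpha_1}\max(1,M)$. It gives
\begin{equation}\label{count}
\cov_M(\Gamma_M')+M^{2s-1}\int_{\Gamma_M'}|\p\psi|^2\lesssim T^{5\alpha_1}\max(1,1/M)^{4-4s}
\end{equation}
for free waves $\psi$ with $\|\vec\psi\|_{\HH^s}\le A$ and frequency at most $T^{\alpha_1}$. So the sets $\Gamma_M'$ with $T^{-c_1}\le M\le T$ are together covered by $T^{3c_1}$ balls of radius at most $T^{c_1}$. Choose an interval $[t_0,t_0+T^{1/2}]\subset[-T,-T/2]$ during which these sets are empty. Let $\phi$ be the free wave with the data of $u$ at $t_0$. From now on all weighted norms are taken on $[t_0,t_1]$.

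\emph{Step 2: $\phi$ hardly interacts with $u$.}
We claim that for a small $c_2=c_2(d,p)$ and $T^{-c_2}\le N\le T^{c_2}$,
\begin{equation}\label{phismall}
\sup_{t_0+T^{1/2}\le t\le t_1}\|\p\phi_N(t)\|_\infty\le T^{-1/5},\qquad\|u_{\le N}(t_0)\|_{p+1}\le T^{-c_2},\qquad X_N[\phi]\le T^{-c_2}.
\end{equation}
The first bound follows from \eqref{norad} and Lemma \ref{past}. The second follows by interpolating $\|u_{\le N}(t_0)\|_\infty\lesssim N^a/\La'+AT^{-ac_1}$ with the $L^{d/a}$ bound.

For the third, let $\psi$ be a spatial translate of $\phi_N$, and estimate $\iint W|\p\psi|^2$ by \eqref{split} with $\La'$ in place of $\La$. Up to powers of $A$, the contributions are as follows.
\begin{itemize}
\item The term $f^{\La'}$ gives $(\La')^{-c}N^{3-2s}\log T$, by Lemma \ref{weak}.
\item The frequencies $M<T^{-c_1}$ give $T^{5\alpha_1}\sum_MM^{2s-1}\lesssim T^{-5\alpha_1}$, by \eqref{count}.
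\item The frequencies $T^{-c_1}\le M\le T$ occur only after time $t_0+T^{1/2}$, and $\sum_MM^2|\Gamma_M'|\lesssim T^{(d+2)c_1}\le T^{1/5}$. By the first bound they give $T^{-1/5}$.
\item For $M>T$, Chebyshev's inequality gives $|\Gamma_M'|\lesssim A^2(\La')^2TM^{-d}$. So these frequencies give $(\La')^2T^{3-d}N^{2a+2}$.
\end{itemize}
This proves \eqref{phismall}.

\emph{Step 3: the energy balance.}
Let $K\simeq T^{c_2(2s-1)/4}$ and $K_0\simeq K^{1/4}$. By \eqref{long2} and \eqref{phismall},
\[
Z_K\lesssim K_0+T^{-c_2}\log T+KT^{-c_2(s-1/2)}\lesssim K^{1/4}.
\]
So $\NN_N\lesssim K^{1/2}$ for all $N\le K$. Put $\varphi=\sum_{1/K<N\le K}\phi_N$. Then \eqref{z1} follows from \eqref{phismall} and interpolation with $L^{d/a}$.

Let $1/K<N\le K$, and let $P$ be $P_{\le K}$ or $P_N$. We have
\[
\frac d{dt}\int\p Pu\cdot\p\phi_N\,dx=-\mu\int P_NF(u)\,\p_tP(\phi_{N/2}+\phi_N+\phi_{2N})\,dx.
\]
By \eqref{nonlin} and \eqref{phismall}, the right side has $L^1_t$ norm $\lesssim N^{-1}K^{1/4}T^{-c_2}\lesssim N^{-1}K^{-3}$. With $P=P_N$ this gives $\|\p\phi_N\|_2\le\|\p u_N(0)\|_2+C/K$, and \eqref{z3} follows.

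The quantity in \eqref{z2} equals
\[
E(\vec u_{\le K})-\int\p u_{\le K}\cdot\p\varphi\,dx+\tfrac12\|\p\varphi\|_2^2.
\]
On $[t_0,t_1]$ the first term varies by $O(K^{-1/2})$, by \eqref{dust}. The second varies by $O(K^{-2})$, by the case $P=P_{\le K}$. The third is constant. At time $t_0$ the data of $u_{\le K}-\varphi$ are those of $u_{\le1/K}$, so there the quantity is $O(A^2K^{2s-2}+T^{-c_2})$. This proves \eqref{z2}.
\end{proof}

\begin{lem}\label{virial}
In the setting of Proposition \ref{zero}, let $w=u_{\le K}$, $v=w-\varphi$ and $y(t)=\|P_{>\lambda}v(t)\|_2^2$. Then on $J_1$
\[
y''\ge4\|\p_tP_{>\lambda}v\|_2^2+c\big(\|\p v\|_2^2+\|w\|_{p+1}^{p+1}\big)-\mathcal R(t),
\]
where $\mathcal R\ge0$ and $\int_{J'}\mathcal R\,dt\lesssim|J'|(A^{p+1}\lambda^{2-2s}+T^{-c})$ for all $J'\subset J_1$ with $|J'|\ge1$.
\end{lem}

\begin{proof}
Write $P_{>\lambda}^2v=w-\zeta$. By \eqref{basic} and \eqref{z1}, $\|\zeta\|_{p+1}^{p+1}\lesssim A^{p+1}\lambda^{2-2s}+T^{-c}$. In the notation of Section \ref{tensor},
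\[
\tfrac12y''=\|\p_tP_{>\lambda}v\|_2^2-\|\nabla P_{>\lambda}v\|_2^2-\int(\mu F(w)+\EE)(w-\zeta)\,dx.
\]
By \eqref{nonlin} and Young's inequality, the last integrand differs from $\mu V$ by at most $\epsilon V+C_\epsilon(H+|\zeta|^{p+1})$. By \eqref{z2},
\[
-\mu\int V\,dx=\|\p v\|_2^2+\tfrac{p-1}2\|\p v\|_2^2+O(T^{-c}).
\]
In particular $\int V\,dx\lesssim\|\p v\|_2^2+T^{-c}$. Now use $\|\p v\|_2\ge\|\p P_{>\lambda}v\|_2$, take $\epsilon$ small, and note that $\iint_{J_1}H\lesssim K^{-3/2}$ by \eqref{z1}.
\end{proof}

\subsection{No local maxima of the frequency}

\begin{ppn}\label{nomax}
Under the hypotheses of Proposition \ref{zero}, with $t_1=T$ and $C_0$ large enough, there is no bubble of frequency $1$ at time $0$.
\end{ppn}

\begin{proof}
Suppose that there is one. Let $B$ be the Euclidean ball of radius $R$ around it, where $R\le T/8$ is dyadic. Apply Lemma \ref{virial} with $\lambda=1/R$ and integrate against a cutoff to $|t|\le2R$. Since $y\lesssim A^2R^{2s}$, we get
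\[
\frac1R\iint_{[-R,R]}|\p v|^2+V\lesssim A^{p+1}R^{2s-2}+T^{-c}.
\]
Form the tensor $Q$ on $J_1$ with $\psi=0$. By \eqref{z1} and \eqref{dust}, $m(B)\lesssim A^{p+1}R^{2s-2}+R^dT^{-c}$. On the other hand $m(B)\ge\La^{-C}$ for $R\ge8R_\La$, by Lemma \ref{heavy}. Taking $R$ comparable to a large power of $\La$, and then $C_0$ large, gives a contradiction.
\end{proof}

\subsection{Counting the bubbles}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $C_0$ as above. Let $\La=A^{C_0}$ and let $T\in[\La^{C_0},2\La^{C_0}]$ be dyadic.

\emph{Step 1: bubbles occur near few times.}
We construct a set $\mathcal T\subset I$ of at most $T^C$ times, containing both endpoints of $I$, such that
\begin{equation}\label{near}
\dist(t,\mathcal T)\le4T/N\qquad\text{for all }(t,x)\in\Gamma_N.
\end{equation}
The Strichartz estimates give $\sum_M\|M^{-1}\p\phi_M^-\|_{S(\R)}^2\lesssim A^2$. If $|\p\phi_M^-(z)|>T^{-1}M^{a+1}$, then half of this lower bound holds on a ball of radius $c/(ATM)$ around $z$. The $S$ norm of $M^{-1}\p\phi^-_M$ on that ball is at least $T^{-C}$. So there is a set of at most $T^C$ times in $I$ such that, for every $M$, the time of each such $z\in I\times\R^d$ is within $1/M$ of the set. We obtain $\mathcal T$ by adding the endpoints of $I$.

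To check \eqref{near} we use a doubling argument as in \cite{PQS}. Start from a bubble of frequency $N$ at time $t$. If there is a bubble of higher frequency within time $T/N$, move to it and repeat. The process stops at a bubble of frequency $N'\ge N$, at a time $t'$ with $|t'-t|\le2T/N$. Apply Proposition \ref{nomax} after translating and rescaling. It shows that either $t'$ is within $T/N'$ of an endpoint of $I$, or \eqref{norad} fails. In both cases $\dist(t',\mathcal T)\le2T/N'$, and \eqref{near} follows.

\emph{Step 2: bubbles occur at few frequencies.}
Let $\lambda=T^{-k}$, where $k$ is a fixed integer with $(2-2s)k\ge9$. Let $T_2$ be a fixed power of $T$ with $T_2^c\ge\lambda^{-1}$, for the constants $c$ of Proposition \ref{zero} and Lemma \ref{virial}. Since $A$ is large, the pair $(\La,T_2)$ satisfies \eqref{adm}. Call a frequency $N$ \emph{quiet} if, after the rescaling which takes $N$ to $T^{-3}$,
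\begin{enumerate}
\item[(a)] $\|\vec u_M(t)\|_{\HH^s}\le T_2^{-2}$ for all $t\in\mathcal T$ and $T_2^{-1}\le M\le T_2$;
\item[(b)] no two points of $\mathcal T$ are at a distance in $[1,2T_2]$.
\end{enumerate}
Since $\sum_M\|\vec u_M(t)\|_{\HH^s}^2\lesssim A^2$, all but $T_2^C$ frequencies are quiet. We show that there are no bubbles of quiet frequency.

Suppose that there is one at time $t_b$, and rescale so that $N=T^{-3}$. Conditions (a), (b) and \eqref{near} are invariant under time reversal. So we may assume that some $t_*\in\mathcal T$ satisfies $0\le t_*-t_b\le4T^4$, and we translate time so that $t_*=5T$. By Bernstein's inequality,
\begin{equation}\label{lower}
\|u_N(t_b)\|_2\gtrsim T^{3s}/\La.
\end{equation}
Let $\rho\ge1$ and $|t-t_*|\le\rho$. Use (a), Duhamel's formula and the last bound of \eqref{basic} for $M\le1/\rho$, and the second bound of \eqref{basic} for $M>1/\rho$. This gives
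\begin{equation}\label{upper}
\sum_{M\ge\lambda}M^{-1}\|\p u_M(t)\|_2\lesssim A^p\rho^s.
\end{equation}
Taking $\rho=5T$ and comparing with \eqref{lower}, we see that $t_b<0$.

By (b), $[-T_2,0]$ lies in $I$ and is at distance at least $4T$ from $\mathcal T$. By \eqref{near} it has no bubble of frequency $>1$. By (a) at the left endpoint of $I$ and Bernstein's inequality, \eqref{norad} holds with $T_2$ in place of $T$. Apply Proposition \ref{zero} and Lemma \ref{virial} with $T_2$ and $t_1=0$. By \eqref{z3} and \eqref{upper}, $\|P_{>\lambda}\varphi(t)\|_2\lesssim A^pT^s$. With \eqref{lower} and \eqref{upper} this gives
\[
y(0)\lesssim A^{2p}T^{2s},\qquad y(2t_b)\lesssim A^{2p}T^{8s},\qquad y(t_b)\gtrsim T^{6s}/\La^2.
\]
Since $(y')^2\le4y\|\p_tP_{>\lambda}v\|_2^2$, Lemma \ref{virial} gives $(\log(1+y))''\ge-\mathcal R$. Our choice of $\lambda$ and $T_2$ makes $|t_b|\int_{2t_b}^0\mathcal R\,dt\lesssim1$. Hence
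\[
T^{12s}\La^{-4}\lesssim y(t_b)^2\lesssim(1+y(0))(1+y(2t_b))\lesssim A^{4p}T^{10s},
\]
which contradicts \eqref{adm}.

\emph{Step 3: conclusion.}
Cut $I$ at the points $t_*+j/N$, where $t_*\in\mathcal T$, the frequency $N$ is not quiet, and $j$ is an integer with $|j|\le4T+1$. This gives at most $T_2^C$ intervals $J$. By Step 2 and \eqref{near}, every bubble on $J$ has frequency at most $1/|J|$. Lemma \ref{Slem}, rescaled, gives $\|u\|_{S(J)}\le A^C$. Since $T_2\le A^C$, summing over $J$ proves \eqref{main}.
\end{proof}

\subsection{The rate of finite energy blow--up}

\begin{proof}[Proof of Theorem \ref{thm2}]
We first note that $\|\p u(t)\|_2$ is unbounded as $t\to T_+$. Otherwise $u(t)-u(0)$ is bounded in $H^1$, so $u$ is bounded in $\dot H^s$. Duhamel's formula and the last bound of \eqref{basic} then show that $\vec u$ is bounded in $\HH^s$. Also $\|u_N\|_\infty\le C_uN^{a+s-1}$, so there are no bubbles of large frequency. By Lemma \ref{Slem}, $u\in S([0,T_+))$, which is impossible.

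Let $\epsilon=\epsilon(d,p)$ be small, let $t_0\ge T_+/2$, and let $N_0$ be large depending on $\epsilon$, $E(\vec u)$ and $T_+$. We claim that
\begin{equation}\label{env}
\sum_M\min(M/N,N/M)^c\|u_M(t_0)\|_{\dot H^s}\ge\epsilon\qquad\text{for }N_0\le N\le(T_+-t_0)^{-1}.
\end{equation}
Squaring, summing over $N$ and using Young's inequality then proves the theorem.

Suppose that \eqref{env} fails, and normalize $t_0=0$ and $N=1$. Then $u$ exists on $[-2,0]$, it blows up by time $1$, and $|E(\vec u)|\le\epsilon^2$. Let $\psi=u_{\le1}(0)$ and $y(t)=\epsilon^2+\|u(t)-\psi\|_2^2$. For small $c$, Bernstein's inequality gives $y(0)+\|\nabla\psi\|_2^2+\|\psi\|_{p+1}^{p+1}\lesssim\epsilon^2$. By conservation of energy,
\[
\tfrac12y''=\tfrac{p+3}2\|\p_tu\|_2^2+\tfrac{p-1}2\|\nabla u\|_2^2-(p+1)E(\vec u)+\int\big(\nabla u\cdot\nabla\psi-F(u)\psi\big)dx,
\]
and $\|u\|_{p+1}^{p+1}\lesssim\|\p u\|_2^2+\epsilon^2$. So for some $\theta=\theta(p)>0$,
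\begin{equation}\label{lev}
y''\ge4(1+\theta)\|\p_tu\|_2^2+\theta\|\p u\|_2^2-C\epsilon^2.
\end{equation}
It follows that $(y^{-\theta})''\le Cy^{-\theta}$. Since $y^{-\theta}>0$ on $[-2,0]$, comparison with a multiple of $\sinh(\sqrt C(t+2))$ gives $y\lesssim y(0)\lesssim\epsilon^2$ on $[-1,0]$. Integrating \eqref{lev} against a cutoff to $[-1,0]$, we find a time $t_1\in[-1,0]$ with $\|\p u(t_1)\|_2\lesssim\epsilon$.

As long as $\|\p u\|_2\le C'\epsilon$ after $t_1$, we have $\|u-\psi\|_{H^1}\lesssim C'\epsilon$. Conservation of energy and Sobolev embedding then give $\|\p u\|_2^2\lesssim\epsilon^2+(C'\epsilon)^{p+1}$. Take $C'$ large and then $\epsilon$ small. By continuity $\|\p u\|_2$ stays bounded up to the blow--up time, a contradiction.
\end{proof}

\end{document}
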